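\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cI{\mathcal{I}}
\def\cR{\mathcal{R}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\Id{\mathrm{Id}}
\def\tr{\operatorname{tr}}
\def\Lip{\operatorname{Lip}}
\def\dist{\operatorname{dist}}
\def\Div{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$ }\vcenter{\hbox{$#2#3$ }}\kern-.57\wd0}}
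\def\dashint{\Xint-}

\begin{document}
\title{Dimension-free partial regularity\\ for optimal transportation maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove partial $C^{1,\alpha}$ regularity and $\eps$-regularity for the Brenier map with constants that do not depend on the dimension, derivatives being measured in the Hilbert--Schmidt norm. Partial regularity then extends to the Wiener space, without any convexity assumption, for densities in $L^p$, $p>1$, which are positive and H\"older continuous near almost every point of their own mass. It fails there if $L^p$ is replaced by finite entropy. The proof rests on a differential inequality for Gaussian averages of the gap in Fenchel's inequality.
\end{abstract}

\section{Introduction}

Fix $\alpha\in(0,1)$ and $d\in\{1,2,\dots,\infty\}$, and let $\gamma$ be the standard Gaussian measure on $\R^d$. For $d=\infty$ this is the Wiener space, with Cameron--Martin space $H=\ell^2$. Given Borel probability densities $\rho_0,\rho_1$ of finite entropy, we set $\mu_i:=\rho_i\gamma$ and study the solution $T$ of
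\begin{equation}\label{OT}
\min_{T\sharp\mu_0=\mu_1}\int|T(x)-x|^2\,d\mu_0,
\end{equation}
where $|\cdot|$ is the Euclidean norm. The optimal plan is unique and is induced by an a.e.\ invertible map. This is Brenier's theorem \cite[Th.~2.12]{Vil} if $d<\infty$. If $d=\infty$ it was proved by Feyel and \"Ust\"unel \cite{FU}, the cost being finite by Talagrand's inequality \cite{Tal}.

Openness, continuity and (Fr\'echet) differentiability refer to the balls $B_r(x)=\{y:|y-x|<r\}$, so that for $d=\infty$ they are understood along $H$. Matrices carry the Hilbert--Schmidt norm. We say that $T$ is \emph{$r$-regular} at $x$ if it is differentiable in $B_r(x)$, with a symmetric derivative satisfying there
\[
\nabla T\ge r\,\Id\qquad\text{and}\qquad \sup|\nabla T-\Id|+[\nabla T]_\alpha\le 1/r .
\]
By a $C^{1,\alpha}$-diffeomorphism we mean a bijection which, together with its inverse, has this property at each point for some $r>0$. Finally, $G_\Lambda(\rho)$ is the set of points $x$ such that $\sup|\log\rho|+[\log\rho]_\alpha\le\Lambda$ in $B_{1/\Lambda}(x)$. We prove the following.

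\begin{theorem}\label{main}
Let $1\le d\le\infty$ and let $\rho_0,\rho_1\in L^p(\gamma)$ for some $p>1$. After a modification on a $\mu_0$-null set, $T$ has the following properties.
\begin{itemize}
\item[(i)] If each $\rho_i$ is positive and $C^{0,\alpha}$ near $\mu_i$-almost every point, then $T$ is a $C^{1,\alpha}$-diffeomorphism between open sets $E$ and $F$ with $\mu_0(E)=\mu_1(F)=1$.
\item[(ii)] For $\Lambda\ge1$ and $\delta>0$ there is $r=r(\alpha,p,\Lambda,\delta)>0$, independent of $d$, such that if $\|\rho_i\|_{L^p(\gamma)}\le\Lambda$ for $i=0,1$, then $T$ is $r$-regular at every point of $G_\Lambda(\rho_0)\cap T^{-1}(G_\Lambda(\rho_1))$ outside a set of $\mu_0$-measure at most $\delta$.
\end{itemize}
\end{theorem}

The range $p>1$ is optimal. In Proposition~\ref{counter} we take $d=\infty$, $\rho_0=1$ and a density $\rho_1$ which has finite entropy, is bounded away from zero and is constant near almost every point, and we find that $T$ is almost everywhere discontinuous.

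Behind Theorem~\ref{main} is an $\eps$-regularity criterion, which we state here for densities with respect to the Lebesgue measure. For $\rho$ positive in $B_R$ let
\[
\{\rho\}_{\alpha,R}:=\sup_{x\in B_R,\ y\in\R^d\setminus\{x\}}\frac{\log\rho(y)-\log\rho(x)}{|y-x|^\alpha}.
\]
This quantity controls the H\"older semi-norm of $\log\rho$ in $B_R$. Outside $B_R$ it only imposes an upper bound on $\rho$.

\begin{theorem}\label{epsreg}
There are $\eps(\alpha)>0$ and $C(\alpha)$ with the following property. Let $d<\infty$, let $T$ be the Brenier map from $\rho_0dx$ to $\rho_1dx$, and set $r:=R/\sqrt d$. If
\begin{equation}\label{small}
\frac1{r^2}\dashint_{B_R}\big(|T-x|^2+|T^{-1}-x|^2\big)dx+r^{2\alpha}\{\rho_0\}_{\alpha,R}^2+r^{2\alpha}\{\rho_1\}_{\alpha,R}^2\le\eps,
\end{equation}
then $T$ is $C^{1,\alpha}$ in $B_{r/C}$, where it satisfies $|\nabla T-\Id|\le\frac12$ and $r^\alpha[\nabla T]_\alpha\le C$.
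\end{theorem}

The scale $R/\sqrt d$ is the right one. For a linear map close to the identity, the first term in \eqref{small} is comparable to $|\nabla T-\Id|^2$. Moreover, for $r=1$ and a small fixed $a>0$, the map $T=x+a|x_1|^\alpha x_1e_1$ with $\rho_1=\1_{T(B_R)}$ satisfies \eqref{small} in every dimension, while $|\nabla T-\Id|>\frac12$ as soon as $a|x_1|^\alpha\ge1$.

In finite dimension, Caffarelli \cite{Caf92} proved regularity for convex targets and showed that $T$ may be discontinuous otherwise. Partial regularity is due to Figalli and Kim \cite{FK}, and to De Philippis and Figalli \cite{DF} for general costs. Goldman and Otto \cite{GO} gave a variational proof, later extended in \cite{OPR}. For smooth data, Chen, Li, Li, Liu and Wu \cite{CLLLW} recently bounded the dimension of the singular set by $d-1$. The partial regularity theorem of \cite{GO} is contained in Theorem~\ref{main}(i) with $d<\infty$: divide the densities by the Gaussian. Their $\eps$-regularity theorem, with its threshold $\eps(\alpha,d)$, follows from Theorem~\ref{epsreg} by covering, once their $L^\infty$ bound has been used to restrict the plan to a product of balls. What is new here is the independence of $d$ and the case $d=\infty$. The earlier proofs degenerate as $d\to\infty$, through John's lemma, or through the exponents $\frac1{d+2}$ and $\frac{d+2}{d+1}$ and the volume ratios in \cite{GO}.

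The dimension-free regularity estimates we know of are global. They include Caffarelli's contraction theorem \cite{Caf00}, the Sobolev estimates on the Wiener space of Bogachev and Kolesnikov \cite{BK} and of Fang and Nolot \cite{FN}, and the Lipschitz bound of Gw\'o\'zd\'z \cite{Gw}. They require a log-concave target or a log-Lipschitz perturbation of one. In Theorem~\ref{main} the densities may vanish on sets of arbitrary shape, and $T$ may jump. We do not determine the optimal dependence of $r$ on $\delta$.

As in \cite{GO}, we prove the decay of an excess energy modulo affine changes of variables. If $T=\nabla u$, our excess is a Gaussian average of the Fenchel gap $u+u^*-|x|^2$. This function is the time integral of half the squared Eulerian velocity, and it is subharmonic when the densities are constant. Harmonic approximation is replaced by a nonlinear Poincar\'e inequality (Lemma~\ref{static}), and the Campanato iteration by a differential equation for the change of variables (Proposition~\ref{decay}). Alexandrov's theorem is replaced by a quantitative differentiation result (Lemma~\ref{diff}). The dissipation $\tr B-\log\det(\Id+B)$ is the remainder in the transport proof of Talagrand's inequality, and combining it with isoperimetry goes back to \cite{CE,FIL}. We also borrow the rotation argument of Maurey and Pisier \cite{Pis} and Maurey's property $(\tau)$ \cite{Mau}. A different monotonicity formula for Brenier maps appears in \cite{CT}.

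Section~\ref{sec:not} fixes the notation. Section~\ref{sec:prelim} contains the Gaussian inequalities, none of which uses the Monge--Amp\`ere equation. In Section~\ref{sec:proofs} we establish Theorem~\ref{epsreg}, then Theorem~\ref{main}, and finally the counterexample.

\section{Notation}\label{sec:not}

We take $d<\infty$ until the proof of Theorem~\ref{main}. No constant and no rate of convergence depends on $d$, unless this is displayed. We write $f\les g$ for $f\le Cg$. The constant $C$ is universal in Section~\ref{sec:prelim}, and may depend on the parameters of the statement at hand in Section~\ref{sec:proofs}. The transpose of $M$ is $M^*$, the Legendre transform of $u$ is $u^*$, and $\Pi_\ell$ is the projection onto the closed ball of radius $\ell$. For $w\in BV$ we write $Dw=\nabla w\,dz+D^sw$.

We also denote by $\gamma$ the Gaussian density, and by $\|\cdot\|_k$ the norm of $L^k(\gamma)$. We set $\av f:=\int f\,d\gamma$ for a function and $\av\lambda:=\int\gamma\,d\lambda$ for a measure. For $(x,z)$ distributed according to $\gamma\otimes\gamma$, let
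\[
x^s:=x\cos s+z\sin s,\qquad \dot x^s:=-x\sin s+z\cos s,\qquad P_sf(x):=\int f(x^s)\,d\gamma(z).
\]
Thus $P_s$ is the Ornstein--Uhlenbeck semigroup at time $-\log\cos s$. It acts on measures through its kernel.

For $t\ge0$ let $\Psi(t):=t-\log(1+t)$. This function is convex, $1$-Lipschitz and comparable to $\min(t,t^2)$, and $\Psi(\sqrt\cdot)$ is concave, hence subadditive. Therefore, for symmetric $B\ge-\Id$,
\[
Q(B):=\tr B-\log\det(\Id+B)\ge\Psi(|B|).
\]
We set $\Psi(Dw):=\Psi(|\nabla w|)dz+|D^sw|$ and, for a convex function $u$,
\begin{equation}\label{Qu}
Q_u:=\Delta u-d-\log\det\nabla^2u\ \ge\ \Psi\big(D(\nabla u-z)\big),
\end{equation}
where $\Delta u$ is the distributional Laplacian and $\nabla^2u$ the Alexandrov Hessian.

\section{Preliminaries}\label{sec:prelim}

We begin with some standard facts; see \cite{Bog,Pis}. By Gaussian isoperimetry and the coarea formula,
\begin{equation}\label{iso}
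\av f\les|\log\delta|^{-1/2}\av{|Df|}\qquad\text{if } f\ge0\text{ and }\gamma(f>0)\le\delta\le\tfrac12 .
\end{equation}
In particular, a function exceeds its median by at most $C\av{|Df|}$ on average. The pair $(x^t,\dot x^t)$ has law $\gamma\otimes\gamma$, and for Sobolev functions
\begin{equation}\label{rot}
f(x^s)-f(x)=\int_0^s\nabla f(x^t)\dot x^t\,dt .
\end{equation}
For vector-valued $f\in BV$ and scalar $1$-Lipschitz $g$, this gives
\begin{equation}\label{rot2}
\iint|f(x^s)-f(x)|\,d\gamma\,d\gamma\le s\av{|Df|},\qquad
\gamma\otimes\gamma\big(|g(x^s)-g(x)|\ge\lambda\big)\le2e^{-\lambda^2/(2s^2)}.
\end{equation}
Bessel's inequality yields, also for vector-valued $f$,
\begin{equation}\label{bessel}
|\nabla P_sf|\le\cot s\,\sup|f|.
\end{equation}
Finally, if $|M-\Id|+|M^{-1}-\Id|\le K$, then there is $k=k(K)<\infty$ such that
\begin{equation}\label{tilt}
\av{|f(b+Mz)|}\le C(K)\,e^{|b|^2}\|f\|_k\qquad\text{for all }b\in\R^d .
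\end{equation}
Indeed, let $s_i$ be the eigenvalues of $MM^*$. The density $\varrho$ of $Mz$ with respect to $\gamma$ satisfies $\av{\varrho^{1+a}}=\prod_i s_i^{-a/2}(1-a(s_i-1))^{-1/2}\le\exp(C\sum_i(s_i-1)^2)$ for small $a=a(K)>0$. One concludes by H\"older's inequality and the Cameron--Martin formula.

The first lemma is a version of the Poincar\'e inequality at the second eigenvalue for an energy of linear growth.

\begin{lemma}\label{poinc}
Let $w\in BV(\R^d;\R^d)$ have compact support and let $S\ge\av{\Psi(Dw)}+|\av w|^2$. Then $\av{\Psi(|w|)}\les S$. Moreover, for every $\delta>0$ there is $K$ such that, if $S$ is small enough in terms of $\delta$ and $\ell:=K\sqrt S$,
\begin{align}
\av{\Psi(|w|)\1_{|w|>\ell}}&\le\delta S,\label{ui}\\
\av{|\Pi_\ell w|^2}&\le\av{\Psi(Dw)}+|\av w|^2+|\av{Dw}|^2+\delta S.\label{second}
\end{align}
\end{lemma}

\begin{proof}
By mollification we may assume that $w$ is smooth. From \eqref{rot} with $s=\pi/2$, the convexity of $\Psi$ and the concavity of $\Psi(\sqrt\cdot)$, we get $\av{\Psi(|w-\av w|)}\le\av{\Psi(\frac\pi2|\nabla w|)}$. The first claim follows.

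Let $\ell\le1/10$, so that $\gamma(|w|>\ell/2)\les K^{-2}$. The function $f:=(\Psi(|w|)-\Psi(\ell/2))_+$ dominates $\frac12\Psi(|w|)\1_{|w|>\ell}$, and
\[
|\nabla f|\le\min(1,|w|)|\nabla w|\les\Psi(|w|)+\Psi(|\nabla w|).
\]
Hence \eqref{iso} gives \eqref{ui} for large $K$.

Let $\bar w:=\Pi_\ell w$ and $\varphi:=\int_0^{\pi/2}P_s(\bar w-\av{\bar w})\tan s\,ds$. Then $(z\cdot\nabla-\Delta)\varphi=\bar w-\av{\bar w}$, and $|\nabla\varphi|\le\pi\ell/2$ by \eqref{bessel}. Since $\Psi^*(t)=t^2/2+O(t^3)$, Young's inequality gives
\[
\operatorname{Var}\bar w=\av{\nabla\bar w:\nabla\varphi}\le\tfrac12\av{\Psi(|\nabla w|)}+\av{|\nabla\varphi|^2}+C\ell^3 .
\]
The Hermite expansion shows that $\av{|\nabla\varphi|^2}\le\frac12\operatorname{Var}\bar w+\frac12|\av{\nabla\bar w}|^2$. Thus
\[
\av{|\bar w|^2}\le\av{\Psi(|\nabla w|)}+|\av{\bar w}|^2+|\av{\nabla\bar w}|^2+CK^3S^{3/2}.
\]
For $g\ge0$ we have $\av{g\1_A}\les(\gamma(A)\av{\Psi(g)})^{1/2}+\av{\Psi(g)}$. It follows that $|\av{w-\bar w}|+|\av{\nabla w-\nabla\bar w}|\les\sqrt S/K+S$ and $|\av w|+|\av{\nabla w}|\les\sqrt S$, whence \eqref{second}.
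\end{proof}

We now introduce the excess. Let $u$ be convex and lower semicontinuous. Let $\eta:\R^d\to[0,1]$ be $1$-Lipschitz, with compact support in the interior of the domains of both $u$ and $u^*$. Set
\[
v_0:=\nabla u-z,\qquad v_1:=z-\nabla u^*,\qquad \Gamma:=u+u^*-|z|^2,\qquad w:=\tfrac12\eta(v_0+v_1),
\]
so that $\nabla\Gamma=v_0-v_1$. Let $m:=\av w$ and let $N$ be the symmetric part of $\av{w\otimes z}=\av{Dw}$. The excess $\E$ and the dissipation $\cD$ are given by
\begin{equation}\label{defs}
\E:=\av{\eta\Gamma},\qquad q:=\av{\eta(Q_u+Q_{u^*})},\qquad \cD:=q+2|m|^2+2|N|^2 .
\end{equation}
The errors due to the cut-off are measured by $\omega:=\1_{\eta<1}+(|v_0|^2+|v_1|^2)\1_{0<\eta<1}$. Note that $\nabla\eta=0$ a.e.\ outside $\{0<\eta<1\}$.

\begin{lemma}\label{static}
Let $\cT\ge\av\omega$ and $\cS:=\cD+\cT$. Then $0\le\Gamma\le v_0\cdot v_1$ a.e.\ in $\{\eta>0\}$, and for $i=0,1$ and every H\"older continuous $W$,
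\begin{gather}
|\av{\eta v_i\otimes z}|\le\av{|D(\eta v_i)|}\les\sqrt q+q+\cT,\qquad \av{\eta|v_i|}\les\sqrt\cS+\cS,\label{s1}\\
|\av{\eta(v_0-v_1)}|\les\cS,\label{s2}\\
|\av{\eta(W(\nabla u)-W)}|+|\av{\eta(W(\nabla u^*)-W)}|\les[W]_\alpha(\sqrt\cS+\cS).\label{s3}
\end{gather}
Moreover, for every $\delta>0$, if $\E$ is small enough in terms of $\delta$, then
\begin{equation}\label{s4}
(4-\delta)\E\le\cD+C\cT .
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1} [The Eulerian velocity]
The pairs $(z,z+v_0)$ and $(z-v_1,z)$ lie in the graph of $\partial u$. Hence
\[
u^*(z)=z\cdot(z-v_1)-u(z-v_1)\le z\cdot(z-v_1)-u(z)+(z+v_0)\cdot v_1 .
\]
Together with Fenchel's inequality this gives $0\le\Gamma\le v_0\cdot v_1$. In particular $|v_i|\le|v_0+v_1|$ and $\Gamma\le\frac14|v_0+v_1|^2$.

For $0<s<1$, every $z$ can be written uniquely as $(1-s)a+sb$ with $b\in\partial u(a)$. We set $v_s(z):=b-a$. The function $s\mapsto\min_a\{u(a)-\frac12|a|^2+\frac1{2s}|z-a|^2\}$ has derivative $-\frac12|v_s(z)|^2$, and it decreases from $u(z)-\frac12|z|^2$ to $\frac12|z|^2-u^*(z)$. Monotonicity of $\partial u$ gives $(1-s)|v_s|^2\le v_s\cdot v_0$ and $s|v_s|^2\le v_s\cdot v_1$. Therefore
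\begin{equation}\label{euler}
\Gamma=\frac12\int_0^1|v_s|^2ds,\qquad |v_s|\le|v_0+v_1| .
\end{equation}

We may assume that $q<\infty$. By \eqref{Qu},
\begin{equation}\label{Dw}
\av{\Psi(Dw)}\le\tfrac12q+\cT,\qquad |\av{Dw}-N|\le\cT,
\end{equation}
and the first part of \eqref{s1} holds. Lemma~\ref{poinc} gives
\begin{equation}\label{psiv}
\av{\Psi(\eta|v_i|)}\les\av{\Psi(|w|)}\les\cS,
\end{equation}
and with it the second part.

\medskip
{\it Step 2} [The interpolants almost preserve $\gamma$]
Let $\vartheta$ be a smooth cut-off, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\chi:=\eta\,\vartheta(|v_0|)$. By \eqref{psiv},
\begin{equation}\label{chi}
\av{1-\chi}+\av{\chi|v_0|^2}+\av{(\eta-\chi)|v_0|}\les\cS .
\end{equation}
For $0<s\le1$ let $T_s:=z+sv_0$. Since $q<\infty$, we have $\nabla^2u>0$ a.e.\ in $\{\chi>0\}$. On the set of such points $T_s$ is injective and $v_s\circ T_s=v_0$. By the area formula, $T_s\sharp(\chi\gamma)=\lambda_s\gamma$ with
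\[
\lambda_s(T_s)J_s=\chi,\qquad -\log J_s=Q(s\nabla v_0)+s(z\cdot v_0-\tr\nabla v_0)+\tfrac12s^2|v_0|^2 .
\]
We have $\av{\chi z\cdot v_0}=\av{\Div(\chi v_0)}$. By the chain rule in $BV$ \cite[Th.~3.96]{AFP},
\[
|\Div(\chi v_0)-\chi\tr\nabla v_0|\les|\nabla\eta|+\eta\1_{|v_0|\ge1}|\nabla v_0|+\eta\tr D^sv_0 .
\]
For the Cantor part we used that $|\tr(AB)|\le\|A\|_{\rm op}\tr B$ when $B\ge0$. Since $|\nabla v_0|\les1+\Psi(|\nabla v_0|)$, the right-hand side has average $\les\cS$. Thus $-\av{\chi\log J_s}\le C\cS$, and
\[
\av{\sqrt{\lambda_s}}=\av{\sqrt{\chi J_s}}\ge\av{\chi(1+\tfrac12\log J_s)}\ge1-C\cS .
\]
As $\av{\lambda_s}\le1$, this means that $\|\sqrt{\lambda_s}-1\|_2^2\les\cS$. By the Cauchy--Schwarz inequality, for every $F$,
\begin{equation}\label{hell}
|\av{\chi F(T_s)}-\av F|\les\sqrt\cS\,\big(\av{|F|^2}+\av{\chi|F(T_s)|^2}\big)^{1/2}.
\end{equation}

\medskip
{\it Step 3} [Proof of \eqref{s2} and \eqref{s3}]
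Take $F:=\Pi_2(\eta v_1)$, so that $F(T_1)=\eta(T_1)v_0$ on $\{\chi>0\}$. By \eqref{psiv} and \eqref{chi}, both the right-hand side of \eqref{hell} and $|\av{F-\eta v_1}|$ are $\les\cS$. In addition,
\[
|\av{\chi F(T_1)-\eta v_0}|\les\cS+\av{\lambda_1\1_{\eta<1}}\les\cS+\gamma(\eta<1)+\|\sqrt{\lambda_1}-1\|_2^2\les\cS .
\]
This proves \eqref{s2}.

For \eqref{s3} assume that $[W]_\alpha=1$ and $\av W=0$. Then $W$ is within distance $1$ of a $1$-Lipschitz function, so $\|W\|_2\les1$. Since $|W(T_1)-W|\le|v_0|^\alpha$, estimates \eqref{hell} and \eqref{chi} give
\[
|\av{\chi W(T_1)}|+|\av{\chi W}|\les\sqrt\cS,\qquad \av{(\eta-\chi)|W(T_1)-W|}\les\cS .
\]
The bound for $u^*$ follows by symmetry.

\medskip
{\it Step 4} [Proof of \eqref{s4}]
If $\cS\ge4\E$ there is nothing to prove. So $\cS$ is small, and $o(\cdot)$ refers to $\cS\to0$. We first show that, uniformly in $s$,
\begin{equation}\label{vsw}
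v_s-w=o(\sqrt\cS)\qquad\text{in measure with respect to }\gamma .
\end{equation}
Let $g:=P_{\cS^{1/8}}\Pi_{\cS^{3/8}}(\eta v_0)$, so that $\Lip g\le\cS^{1/4}$ by \eqref{bessel}. By \eqref{psiv}, we have $\eta=1$ and $|v_0|\le\cS^{3/8}$ outside a set of measure $o(1)$. Then \eqref{rot2} and \eqref{s1} show that $v_0-g=o(\sqrt\cS)$ in measure. The same holds for $|v_s-g|\circ T_s\le|v_0-g|+\cS^{1/4}|v_0|$. Applying \eqref{hell} to $F=\min(1,|v_s-g|/\sqrt\cS)$, with $F=1$ where $v_s$ is undefined, we get $v_s-g=o(\sqrt\cS)$ in measure for all $s\in[0,1]$. This implies \eqref{vsw}.

Let $\delta'>0$ and let $\ell=K\sqrt\cS$ be given by Lemma~\ref{poinc} for $\delta'$. We split $\E$ into three parts. The set $\{\eta<1\}$ contributes at most $\cT$. On $\{\eta=1,|w|\le\ell\}$ we have $|v_s|\le2\ell$, so by \eqref{euler} and \eqref{vsw} this set contributes at most $\frac12\av{|\Pi_\ell w|^2}+o(\cS)$. On $\{\eta=1,|w|>\ell\}$ we use
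\[
\Gamma\le\min(|w|^2,1)+f,\qquad f:=(\eta\Gamma-1)_+ .
\]
The first term contributes $\les\delta'\cS$ by \eqref{ui}. The function $f$ vanishes outside $\{\eta<1\}\cup\{|w|>1\}$, a set of measure $\les\cS$, and $|\nabla f|\les\omega+\Psi(|w|)$. Hence $\av f=o(\cS)$ by \eqref{iso}. Collecting terms and using \eqref{second} and \eqref{Dw}, we find
\[
\E\le\tfrac14\cD+C\cT+(C\delta'+o(1))\cS,
\]
which gives \eqref{s4}.
\end{proof}

The last lemma of this section provides a scale, bounded below independently of $d$, at which a $BV$ map is nearly affine around most points.

\begin{lemma}\label{diff}
Let $g\in BV(\R^d;\R^d)$ have compact support and satisfy $\av{|g|}+\av{|Dg|}\le1$. For every integer $J\ge10$ there are $\theta\in[J^{-J},J^{-1}]$ and an average $\cM$ of the operators $P_s$, $0<s\le\theta$, such that $B:=\cM Dg$ satisfies
\[
\sup_{0\le s\le4\theta}\iint\min\Big(1,\frac{|g(x^s)-g(x)-sB(x)z|}{\theta}\Big)d\gamma\,d\gamma=o(1)
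\]
as $J\to\infty$, uniformly in $g$ and $d$.
\end{lemma}

\begin{proof}
Let $\theta_j:=J^{-j}$ and $\cA_j:=\dashint_0^{4\theta_j}P_s\,ds$. For $0\le j\le J$ let $\cM_j:=\cA_{j+1}\cdots\cA_{J+1}$ and $B_j:=\cM_jDg$. Since $P_sP_t=P_{s'}$ with $s'\le s+t$, the operator $\cM_j$ is an average of $P_s$ with $s\le5\theta_j/J$.

Let $\Theta(B):=\sqrt{1+|B|^2}$. By Jensen's inequality, $\av{\Theta(B_j)}\in[1,2]$ is nondecreasing in $j$. We pick $j\ge1$ with $\av{\Theta(B_j)}-\av{\Theta(B_{j-1})}\le1/J$, drop the index $j$, and write $\bar B:=B_{j-1}=\cA B$. The average $\tilde g$ of $P_sg/\cos s$ corresponding to $\cM$ satisfies $D\tilde g=B\,dz$, and $\|\tilde g-g\|_1\les\theta/J$ by \eqref{rot2}. In view of \eqref{rot}, it suffices to show that
\begin{equation}\label{goal}
\dashint_0^{4\theta}|B(x^t)\dot x^t-B(x)z|\,dt=o(1)\qquad\text{in measure.}
\end{equation}

Let $\mathbb E$ denote the average over $(x,z)$ and $t\in(0,4\theta)$. The choice of $j$ means that
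\[
\mathbb E\big[\Theta(B(x^t))-\Theta(\bar B(x))-\Theta'(\bar B(x)):(B(x^t)-\bar B(x))\big]\le1/J .
\]
The integrand is nonnegative, and where $|\bar B(x)|\le\lambda$ it is at least $c(\lambda)\Psi(|B(x^t)-\bar B(x)|)$. So for each fixed $\lambda$,
\begin{equation}\label{osc}
\mathbb E\big[\1_{|\bar B(x)|\le\lambda}|B(x^t)-\bar B(x)|\big]=o(1),\qquad \gamma(|\bar B|>\lambda)+\gamma(|B|>\lambda)\le2/\lambda .
\end{equation}
Split $B=b+b'$ with $b:=\Pi_\lambda B$. Where $|\bar B(x)|\le\lambda$ we have $|b'(x^t)|\le|B(x^t)-\bar B(x)|$. From $|b'\dot x^t|\le\lambda|b'|+|b'\dot x^t|^2/(\lambda|b'|)$ and the independence of $x^t$ and $\dot x^t$, we obtain
\begin{equation}\label{large}
\mathbb E\big[\1_{|\bar B(x)|\le\lambda}|b'(x^t)\dot x^t|\big]\le o(1)+1/\lambda .
\end{equation}
Next, \eqref{osc} shows that $B(x^t)-\bar B(x)=o(1)$ in measure. Hence
\[
\|b\|_2^2-\|\cA b\|_2^2\le\mathbb E|b(x^t)-\Pi_\lambda\bar B(x)|^2=o(1).
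\]
In terms of the Hermite expansion $b=\sum b_k$, this gives $\sum\min(1,k\theta^2)\|b_k\|_2^2=o(1)$. The function $b_k(x^t)\dot x^t$ lies in the Hermite space of degree $k+1$ on $\R^{2d}$. Its $t$-derivative at $t=0$ has components
\[
\sum_{l,n}\partial_n(b_k)_{il}\,(z_lz_n-\delta_{ln})+\sum_l(\partial_l-x_l)(b_k)_{il},
\]
so that its squared $L^2$ norm is at most $3\|\nabla b_k\|_2^2+\|b_k\|_2^2=(3k+1)\|b_k\|_2^2$. By rotation invariance the same holds for all $t$. Therefore
\[
\mathbb E|b(x^t)\dot x^t-b(x)z|^2\les\sum_k\min(1,(k+1)\theta^2)\|b_k\|_2^2=o(1).
\]
Since $\lambda$ is arbitrary, this together with \eqref{osc} and \eqref{large} proves \eqref{goal}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We treat the two reference measures together: $\mu_i=\rho_idx$ if $\kappa=0$, and $\mu_i=\rho_i\gamma$ if $\kappa=1$. We write $T=\nabla u$ and $T^{-1}=\nabla u^*$. Suppose we are given functions $V_i$ on $\R^d$ with $[V_i]_\alpha\le L$, and compactly supported Lipschitz functions $\zeta_i:\R^d\to[0,1]$, such that
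\[
\rho_i=e^{V_i}\quad\text{a.e.\ in a neighborhood of the support of }\zeta_i .
\]
Let $U_0:=(\log\rho_1-V_1)_+\circ T$ and $U_1:=(\log\rho_0-V_0)_+\circ T^{-1}$. We assume that $U_i\in L^1(\mu_i)$. Both functions vanish if $\rho_i\le e^{V_i}$ for $i=0,1$. The Jacobian equation \cite[Th.~4.8]{Vil} gives, a.e.\ where $\rho_0=e^{V_0}$,
\begin{equation}\label{jac}
\log\det\nabla T\ge V_0-V_1(T)-U_0+\tfrac\kappa2(|T|^2-|x|^2),
\end{equation}
and symmetrically for $T^{-1}$.

A \emph{$K$-frame} is a quadruple $(\sigma,x,y,M)$, made of a scale $\sigma>0$, two points and a matrix, with
\[
|x-y|+|M-\Id|+|M^{-1}-\Id|\le K,\qquad \sigma(1+K)(2+\Lip\zeta_0+\Lip\zeta_1)\le1 .
\]
With $c:=\sqrt{1-\kappa\sigma^2}$, it defines the following functions of $z$:
\[
X:=cx+\sigma Mz,\qquad Y:=cy+\sigma M^{-*}z,\qquad \eta:=\zeta_0(X)\zeta_1(Y).
\]
We attach to the frame the quantities \eqref{defs} for $\eta$ and $\hat u(z):=\sigma^{-2}(u(X)-c\sigma y\cdot Mz)$. A direct computation gives
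\begin{gather*}
\Gamma=\sigma^{-2}\big(u(X)+u^*(Y)-X\cdot Y\big),\\
Z_0:=T(X)-Y=\sigma M^{-*}v_0,\qquad Z_1:=T^{-1}(Y)-X=-\sigma Mv_1 .
\end{gather*}
We apply Lemma~\ref{static} with
\[
\cT:=\big\|\omega\,\big(1+|\nabla\zeta_0(X)\cdot(x/c-X)|+|\nabla\zeta_1(Y)\cdot(y/c-Y)|\big)\big\|_2 .
\]
We first compute how the excess changes as the frame shrinks and moves.

\begin{lemma}\label{evol}
Consider a curve of $K$-frames, parametrized by $\tau$, which solves
\begin{equation}\label{ode}
\dot\sigma=-\sigma,\quad c\dot x=\sigma M(h-\bar m),\quad c\dot y=\sigma M^{-*}(h+\bar m),\quad \dot M=-M\bar N,
\end{equation}
where the vectors $h,\bar m$ and the symmetric matrix $\bar N$ are piecewise continuous in $\tau$. Then $\E$ is locally Lipschitz and, for a.e.\ $\tau$,
\begin{multline}\label{dE}
\dot\E\le2\E-q-2\bar m\cdot m-2\bar N:N+h\cdot\av{\eta(v_0-v_1)}\\
+C(1+|h|+|\bar m|+|\bar N|)\cT+2\av{\eta(U_0(X)+U_1(Y))}+\cR .
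\end{multline}
With constants depending only on $K$, the remainder satisfies both
\begin{align}
|\cR|&\les(L\sigma^\alpha+\kappa\sigma)(\sqrt\cS+\cS),\label{R1}\\
|\cR|&\les(1+L)\big(1+\sigma\av{\eta(|v_0|+|v_1|)}\big)+\sigma^2(q+\cT).\label{R2}
\end{align}
\end{lemma}

\begin{proof}
The function $\eta\Gamma$ is locally Lipschitz in $(\tau,z)$ and compactly supported in $z$, so we may differentiate under the integral. We have
\[
\dot X=\frac{\kappa\sigma^2}{c}x+\sigma M(h-z-\bar m-\bar Nz)=\frac xc-X+\sigma M(h-\bar m-\bar Nz).
\]
The same holds for $\dot Y$, with $y,M^{-*},-\bar m,-\bar N$ in place of $x,M,\bar m,\bar N$. Since $\dot\eta=0$ a.e.\ outside $\{0<\eta<1\}$, and $\Gamma\le\omega$ on that set, the second expression yields $|\av{\dot\eta\Gamma}|\les(1+|h|+|\bar m|+|\bar N|)\cT$. The first one yields
\begin{equation}\label{dG}
\dot\Gamma=2\Gamma+\frac\kappa c(x\cdot Z_0+y\cdot Z_1)+(h-z)\cdot(v_0-v_1)-(\bar m+\bar Nz)\cdot(v_0+v_1).
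\end{equation}

Let $\mathcal V:=V_1(T(X))-V_1(Y)+V_0(T^{-1}(Y))-V_0(X)$. We add \eqref{jac} at $X$ to its counterpart at $Y$ and drop the terms $\frac\kappa2|Z_i|^2$. As the factors $\det M$ cancel, we obtain
\begin{equation}\label{sub}
\Delta\Gamma\ge Q_{\hat u}+Q_{\hat u^*}-\mathcal V-U_0(X)-U_1(Y)+\kappa(Y\cdot Z_0+X\cdot Z_1).
\end{equation}
With $\mathcal W:=z\cdot\big(((M^*M)^{-1}-\Id)v_0-(M^*M-\Id)v_1\big)$, we have
\[
Y\cdot Z_0+X\cdot Z_1=c(y\cdot Z_0+x\cdot Z_1)+\sigma^2z\cdot(v_0-v_1)+\sigma^2\mathcal W .
\]
Integration by parts gives $\av{\eta z\cdot(v_0-v_1)}\ge\av{\eta\Delta\Gamma}-C\cT$. Therefore
\[
c^2\av{\eta z\cdot(v_0-v_1)}\ge q-C\cT+\av{\eta(\kappa c(y\cdot Z_0+x\cdot Z_1)+\kappa\sigma^2\mathcal W-\mathcal V-U_0(X)-U_1(Y))}.
\]
Inserting this into the average of \eqref{dG} proves \eqref{dE} with
\[
\cR:=\frac1{c^2}\av{\eta\mathcal V}+\frac\kappa c(x-y)\cdot\av{\eta(Z_0-Z_1)}-\frac{\kappa\sigma^2}{c^2}\av{\eta\mathcal W}.
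\]
Estimate \eqref{R1} follows from \eqref{s1} and from \eqref{s3} applied to $W=V_1(Y)$ and $W=V_0(X)$. Estimate \eqref{R2} follows from \eqref{s1} and $|\mathcal V|\le L(2+|Z_0|+|Z_1|)$.
\end{proof}

We now let the frame follow the steepest descent of the excess. This gives the $\eps$-regularity criterion on which both theorems rest.

\begin{proposition}\label{decay}
For every $K$ there are $\eps_0,\beta>0$, depending only on $\alpha$ and $K$, with the following property. Assume that $\rho_i\le e^{V_i}$ for $i=0,1$, and let $(\sigma_0,x_0,y_0,M_0)$ have excess $\E_0$. Assume that all quadruples with
\begin{equation}\label{near}
\sigma\le\sigma_0,\quad |x-x_0|+|y-y_0|\le\sigma_0,\quad |M-M_0|+|M^{-1}-M_0^{-1}|\le1
\end{equation}
are $K$-frames and satisfy $\cT\le t(\sigma)$ for some measurable function $t$. If
\[
\cI:=\E_0+L^2\sigma_0^{2\alpha}+\kappa\sigma_0^2+\int_0^{\sigma_0}(t+t^2)\frac{\sigma_0^2\,d\sigma}{\sigma^3}\le\eps_0,
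\]
then $T$ is $C^{1,\alpha}$ in $B_{\beta\sigma_0}(x_0)$, and in this ball
\[
\sup|\nabla T-(M_0M_0^*)^{-1}|+\sigma_0^\alpha[\nabla T]_\alpha\le C(\alpha,K)\sqrt\cI .
\]
\end{proposition}

\begin{proof}
{\it Step 1} [Decay of the excess]
Fix $a\in B_{\beta\sigma_0}(x_0)$ and let $\xi:=(x-a)/\sigma$. Starting from the given frame, we solve \eqref{ode} with
\[
\bar m=m,\qquad\bar N=N,\qquad h=-cM^{-1}\xi,\qquad\text{so that}\qquad\dot\xi=-Mm/c .
\]
Since $m$ and $N$ depend continuously on the frame, a local solution exists by Peano's theorem. Fix $\delta>0$ small enough that $(1-2\delta)(4-\delta)\ge3+\alpha$. We continue the solution as long as \eqref{near} holds, $|\xi|\le4\beta$, and $\E$ is small enough for \eqref{s4}.

If $\beta$ and $\eps_0$ are small, then \eqref{dE}, \eqref{R1}, \eqref{s2} and Young's inequality give
\[
\dot\E\le2\E-(1-\delta)\cD+C(\cI e^{-2\alpha\tau}+t+t^2).
\]
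By \eqref{s4} it follows that
\[
\dot\E+(1+\alpha)\E+\delta\cD\le C(\cI e^{-2\alpha\tau}+t+t^2).
\]
We multiply by $e^{(1+\alpha)\tau}$ and integrate. On the interval of existence this yields
\begin{equation}\label{rate}
\E(\tau)+\int_\tau^{\tau+1}\cD\les\cI e^{-2\alpha\tau},\qquad\text{hence}\qquad\int_\tau^\infty(|m|+|N|)\les\sqrt\cI\,e^{-\alpha\tau}.
\end{equation}
Consequently $|\xi|\le\beta+C\sqrt\cI$, $|M-M_0|\les\sqrt\cI$ and $|x-x_0|+|y-y_0|\les(\beta+\sqrt\cI)\sigma_0$. If we choose first $\beta$ and then $\eps_0$ small, none of the constraints is ever saturated, and the solution is global. Moreover $(MM^*)^{-1}$ converges to some $A$, with
\begin{equation}\label{limitA}
|(MM^*)^{-1}-A|\les\sqrt\cI\,(\sigma/\sigma_0)^\alpha .
\end{equation}

\medskip
{\it Step 2} [Identification of the limit]
This step is qualitative, and $d$ is fixed. By \eqref{rate} there are $\tau_n\in[n,n+1]$ along which $\cS\to0$. By \eqref{s1}, $\nabla\hat u-z\to0$ in measure along this sequence. Hence the domains of the convex functions $\hat u$ exhaust $\R^d$, and $\partial\hat u$ converges locally uniformly to the identity. Since $cx-a=O(\sigma)$, this means that
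\[
\partial u(a')-\partial u(a)=A(a'-a)+o(\sigma(\tau_n))\qquad\text{uniformly for }|a'-a|\le\sigma(\tau_n).
\]
Consecutive scales $\sigma(\tau_n)$ have bounded ratio. So $T$ is differentiable at $a$, and $\nabla T(a)=A$.

\medskip
{\it Step 3} [H\"older continuity]
Let $a'\ne a$ be another point of $B_{\beta\sigma_0}(x_0)$. We follow the above solution until $\sigma=|a-a'|/(2\beta)$, and then replace $a$ by $a'$ in the definition of $\xi$. This makes $\xi$ jump by $2\beta$, so Steps 1 and 2 apply to the new curve as well. At the switching time, \eqref{limitA} holds both for $\nabla T(a)$ and for $\nabla T(a')$. Thus $|\nabla T(a)-\nabla T(a')|\les\sqrt\cI\,(|a-a'|/\sigma_0)^\alpha$.
\end{proof}

To deduce Theorem~\ref{epsreg} we have to pass from the average over $B_R$, which is concentrated near $\partial B_R$, to a Gaussian average at a smaller scale.

\begin{proof}[Proof of Theorem~\ref{epsreg}]
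By scaling we take $r=1$ and $R=\sqrt d$. With $L:=\sqrt\eps$, the functions $V_i(y):=\inf_{x\in B_R}(\log\rho_i(x)+L|y-x|^\alpha)$ satisfy $[V_i]_\alpha\le L$ and $\rho_i\le e^{V_i}$, with equality in $B_R$.

\medskip
{\it Step 1} [Spherical means]
In this step $\Gamma$, $v_0$ and $v_1$ are those of $u$ itself. Let $\bar\Gamma(s)$ be the mean of $\Gamma$ over $\partial B_s$. Since $\Gamma\le v_0\cdot v_1$, there is $s_0\in[R/2,R)$ with $\bar\Gamma(s_0)\le\eps$. We claim that
\begin{equation}\label{sphere}
F:=\sup_{s\le s_0}\bar\Gamma(s)\les\sqrt\eps .
\end{equation}
Let $s\le s_0$ and $q(s):=\dashint_{B_s}(Q_u+Q_{u^*})$. The monotone radial map from $\gamma$ to the uniform measure on $B_s$ is $Cs/\sqrt d$-Lipschitz. Indeed, its profile $\varrho$ satisfies $(\varrho(t)/t)^d=|B_s|\dashint_{B_t}\gamma$, so that $\varrho'\le\varrho/t\le(|B_s|\gamma(0))^{1/d}$. Hence \eqref{rot2} with angle $\pi/2$ gives
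\[
\dashint_{B_s}\Big|v_i-\dashint_{B_s}v_i\Big|\les\dashint_{B_s}|Dv_i|\les1+q(s).
\]
For $|e|=1$ and $\lambda>0$, the convexity of $u$ and Fenchel's inequality give
\begin{equation}\label{vG}
\lambda e\cdot v_0(x)\le\lambda^2+\Gamma(x+\lambda e),
\end{equation}
and the same holds for $-v_1$. We take $\lambda=s/(2\sqrt d)$ and $e$ in the direction of the mean of $v_0$, respectively of $-v_1$. Averaging over $B_s\cap(B_s-\lambda e)$, which fills at least half of $B_s$, we get
\[
\dashint_{B_s}|v_i|\les1+q(s)+\frac{\sqrt d}{s}F .
\]
As in \eqref{sub}, we have $\Delta\Gamma\ge Q_u+Q_{u^*}-L(2+|v_0|+|v_1|)$ in $B_R$. For small $L$ and a.e.\ $s\le s_0$ it follows that
\[
\bar\Gamma'(s)=\frac sd\dashint_{B_s}\Delta\Gamma\ge-\frac{CL}{\sqrt d}(1+F).
\]
Thus $F\le\eps+CL(1+F)$, which proves \eqref{sphere}.

\medskip
{\it Step 2} [Conclusion]
The mean-value inequality for the nonnegative convex function $u+u^*$ bounds it by $4^d(1+d)$ in $B_{3R/4}$. By \eqref{vG} with $\lambda=1/4$, we get $|T|+|T^{-1}|\le C^d$ in $B_{R/2}$.

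Let $\zeta_0=\zeta_1:=\min(1,(2-4|x|/R)_+)$, and consider the frame $(\sigma_0,0,0,\Id)$ with $\sigma_0$ small. By \eqref{sphere}, $\E_0\les\sigma_0^{-2}\sqrt\eps$. The quadruples \eqref{near} are $2$-frames. For them, $\eta<1$ implies $|z|\ge R/(16\sigma)$, an event of measure at most $2^{d/2}e^{-d/(1024\sigma^2)}$. Hence, if $\sigma_0$ is below a universal constant,
\[
\cT\le C^d\sigma^{-2}e^{-d/(2048\sigma^2)}\le e^{-1/(C\sigma^2)}=:t(\sigma).
\]
Choosing first $\sigma_0$ and then $\eps$ small in terms of $\alpha$, we make $\cI$ as small as needed. Proposition~\ref{decay} concludes the proof.
\end{proof}

We turn to partial regularity. We first prove the finite-dimensional estimate, in a form which is stable under approximation.

\begin{proposition}\label{uniform}
Let $d<\infty$, $\mu_i=\rho_i\gamma$ and $\|\rho_i\|_p\le\Lambda$ with $p>1$. Assume that $\rho_i=e^{V_i}$ a.e.\ in $\{f_i>1\}$, where $\sup|V_i|$, $[V_i]_\alpha$ and $\Lip f_i$ are at most $\Lambda$. Let
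\[
G:=\{f_0\ge4\}\cap\{f_1\circ T\ge4\}.
\]
For every $\delta>0$ there is $r=r(\alpha,p,\Lambda,\delta)>0$ such that $T$ is $r$-regular at every point of $G$ outside a set of $\mu_0$-measure at most $\delta$.
\end{proposition}

\begin{proof}
Replacing $f_i$ by $\min(f_i,R-|x|)$ with $R$ large, we may assume that $\zeta_i:=\min(1,(f_i-2)_+)$ has compact support. On $\{f_i>1\}$ the measures $\mu_i$ and $\gamma$ are comparable. For $x\in G$ we always write $y:=T(x)$.

In this proof a quantity is $O(1)$ if the measure of the set where it exceeds $\lambda$ tends to zero as $\lambda\to\infty$, and it is $o(1)$ if it tends to zero in measure. Both are meant uniformly in $d$ and in the data, and $O(1)$ also uniformly in the scale.

\medskip
{\it Step 1} [Global bounds]
Let $\varphi_0:=u-\frac12|x|^2$ and $\varphi_1:=u^*-\frac12|x|^2$. Then $\varphi_0(a)+\varphi_1(b)\ge-\frac12|a-b|^2$, with equality for $b=T(a)$. The Pr\'ekopa--Leindler inequality gives $\av{e^{-\varphi_0/2}}\av{e^{-\varphi_1/2}}\le1$. With $p'=p/(p-1)$, the Cauchy--Schwarz and H\"older inequalities then yield
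\begin{equation}\label{moments}
\int e^{|T-x|^2/(8p')}d\mu_0\le\prod_{i=0,1}\Big(\int e^{-\varphi_i/(2p')}d\mu_i\Big)^{1/2}\le\Lambda,\qquad \int e^{(p-1)U_0}d\mu_0\les1,
\end{equation}
the last bound coming from $\|\rho_1\|_p\le\Lambda$. By \eqref{jac},
\[
Q_u\le\Div(T-x)-x\cdot(T-x)+2\Lambda+U_0\qquad\text{in }\{f_0>1\}.
\]
We multiply by $\zeta_0\gamma$ and integrate by parts. The same arguments apply to $T^{-1}$. With $g_0:=\zeta_0(T-x)$ and $g_1:=\zeta_1(T^{-1}-x)$, we obtain
\begin{equation}\label{BV}
\av{\zeta_0Q_u}+\av{|Dg_0|}+\av{|Dg_1|}\les1 .
\end{equation}

\medskip
{\it Step 2} [The cut-off errors]
For every $K$ there are $\sigma_*>0$ and a measurable function $t(x,\sigma)$ such that $\cT\le t(x,\sigma)$ for all $K$-frames $(\sigma,x',y',M)$ with $|x'-x|,|y'-y|\le\sigma_*$, and
\begin{equation}\label{tails}
\int_G(t+t^2)\,d\mu_0\le Ce^{-1/(C\sigma^2)} .
\end{equation}
Here and below, constants may depend on $K$. To see this, write $\sigma=\sin s$ and consider the functions of $(x,z)$
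\[
I_0:=\1_{\zeta_0(x^s)<1},\qquad A_0:=1+|T(x^s)-x^s|\1_{\zeta_0(x^s)>0}+|\nabla\zeta_0(x^s)\cdot\dot x^s| .
\]
Define $I_1$ and $A_1$ in the same way with $y$, $T^{-1}$ and $\zeta_1$. We have $x/c-x^s=-\dot x^s\tan s$, and $X=cx+\sigma(b+Mz)$ with $|b|\le\sigma_*/\sigma$. So the integrand in $\cT$ is at most
\[
C\sigma^{-2}(I_0+I_1)\big(A_0+A_1+|(M-M^{-*})z|\big)^3,
\]
where $I_0,A_0$ are evaluated at $b+Mz$, and $I_1,A_1$ at the corresponding point for $Y$. By H\"older's inequality and \eqref{tilt}, we may take, for some $k=k(K)$,
\[
t:=C\sigma^{-2}e^{C\sigma_*^2/\sigma^2}(\|I_0\|_k+\|I_1\|_k)(\|A_0\|_k+\|A_1\|_k)^3,
\]
the norms being taken in $z$. On $G\times\R^d$, all moments of $A_i$ are bounded, by \eqref{moments} and the independence of $x^s$ and $\dot x^s$. By \eqref{rot2} applied to $f_i$, the integral of $I_i$ is $\les e^{-1/(2\Lambda^2s^2)}$. This gives \eqref{tails} if $\sigma_*$ is small.

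\medskip
{\it Step 3} [Frames centered on the graph]
Let $G_K:=G\cap\{|T-x|\le K\}$, and consider $K$-frames $(\sigma,x,y,M)$ with $x\in G_K$ and $M$ symmetric. Since $\eta|Z_0|\le|g_0(X)|+|X-Y|$, and likewise for $Z_1$, \eqref{tilt} and \eqref{moments} provide a function $n$, independent of $M$, with
\begin{equation}\label{n}
\sigma\|\eta v_i\|_4\le n(x,\sigma),\qquad\int_{G_K}n\,d\mu_0\les1 .
\end{equation}
On $\{\eta=1\}$ we have
\begin{equation}\label{Z}
\begin{aligned}
Z_0&=g_0(X)-cg_0(x)+\sigma(M-M^{-1})z,\\
Z_1&=g_1(Y)-cg_1(y)-\sigma(M-M^{-1})z .
\end{aligned}
\end{equation}
For $M=\Id$, it follows from \eqref{rot2}, \eqref{BV} and \eqref{tails} that $\av{\eta|v_i|}=O(1)$. Both $\sqrt{\eta\Gamma}$ and $|\nabla(\eta\Gamma)|$ are bounded by $\eta(|v_0|+|v_1|)+\omega$. So the median of $\eta\Gamma$ is $O(1)$, and \eqref{iso} gives
\begin{equation}\label{untilted}
\av{\eta|v_i|}+\E=O(1)\qquad\text{on }G_K\text{, for }M=\Id .
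\end{equation}

\medskip
{\it Step 4} [Reduction to $\rho_i\le e^{V_i}$]
Let $\sigma_0$ be small. For $x\in G_K$, let $e(x)$ be a measurable choice of maximizer over $|e|\le\sigma_0$ of
\[
\Gamma_x(e):=u(x+e)+u^*(y+e)-(x+e)\cdot(y+e),
\]
and set $e:=0$ outside $G_K$. Let $\E_e(\sigma)$ be the excess of the frame $(\sigma,x+e,y+e,\Id)$. Then $\sigma^2\E_e(\sigma)\to\Gamma_x(e)$ as $\sigma\to0$. We apply \eqref{dE} with $h=\bar m=0$ and $\bar N=0$, and we use \eqref{R2}. With $W_i:=\zeta_iU_i+|g_i|$, this gives
\begin{equation}\label{green}
\Gamma_x(e)\le\sigma_0^2\E_e(\sigma_0)+C\int_0^{\sigma_0}\big(1+t+\av{W_0(X)+W_1(Y)}\big)\sigma\,d\sigma .
\end{equation}

Let $\nu_\sigma$ be the law of $X=c(x+e(x))+\sigma z$ under $\gamma\otimes\gamma$. It is the Ornstein--Uhlenbeck evolution of $\nu_0$ at time $-\log c$. By the evolution variational inequality \cite[Sec.~11.2]{AGS}, the time integral of the relative entropy along this flow is at most half the squared Wasserstein distance from $\nu_0$ to $\gamma$. Hence
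\[
\int_0^{\sigma_0}\operatorname{Ent}(\nu_\sigma|\gamma)\,\sigma\,d\sigma\le\tfrac12\sigma_0^2 .
\]
By \eqref{moments} we have $\av{e^{W_0/C}}\les1$, so that $\int W_0\,d\nu_\sigma\les1+\operatorname{Ent}(\nu_\sigma|\gamma)$. The same reasoning applies to $W_1$, with the shift $e\circ T^{-1}$. So the last term of \eqref{green} is $O(\sigma_0^2)$.

As for the first term, the shift by $e$ translates $\eta\Gamma$ by a vector of length at most $1$. In terms of the frame $(\sigma_0,x,y,\Id)$, the Cameron--Martin formula and Poincar\'e's inequality therefore give
\[
\E_e(\sigma_0)\les\|\eta\Gamma\|_2\les\E+\cT+\sum_i\|\eta v_i\|_1^{1/3}\|\eta v_i\|_4^{2/3}=O(\sigma_0^{-2/3}),
\]
by \eqref{n} and \eqref{untilted}. We conclude that $\max_{|e|\le\sigma_0}\Gamma_x(e)=O(\sigma_0^{4/3})$. Now
\[
\Gamma_x(e)+|e|^2=\big(u(x+e)-u(x)-y\cdot e\big)+\big(u^*(y+e)-u^*(y)-x\cdot e\big)
\]
is a sum of two nonnegative convex functions. Hence
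\[
\sup_{B_{\sigma_0/2}(x)}|T-y|+\sup_{B_{\sigma_0/2}(y)}|T^{-1}-x|=O(\sigma_0^{1/3}).
\]
We fix $K$ large and then $\sigma_0\le1/\Lambda$ small, so that the left-hand side is at most $1/\Lambda$ on a set $G'\subset G$ with $\mu_0(G\setminus G')\le\delta/2$.

We now restrict the optimal plan to $\{f_0>1\}\times\{f_1>1\}$. The potential $u$ is unchanged. The new marginal densities are at most $e^{V_i}$, with equality in the $\sigma_0/2$-neighborhoods of $G'$ and $T(G')$ respectively. We may assume that their mass is at least $\delta$, and we normalize it. We replace $f_0$ by $4-6\dist(\cdot,G')/\sigma_0$, and $f_1$ likewise. At the price of increasing $\Lambda$ and decreasing $\delta$, we may thus assume that $\rho_i\le e^{V_i}$. We use Steps 1--3 for these new data.

\medskip
{\it Step 5} [Choice of the scale and of the matrix]
We apply Lemma~\ref{diff} to a fixed multiple of $g_0$ and obtain $\theta$, $\cM$ and $B=\cM Dg_0$. From now on $o(1)$ refers to $J\to\infty$. The field $\tilde B:=\cM(\zeta_0(D^2u-\Id))$ is symmetric. By \eqref{rot2} and \eqref{moments},
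\[
B-\tilde B=\cM((T-x)\otimes\nabla\zeta_0)=o(1)\qquad\text{on }G .
\]
The function $Q$ is convex, $Q(0)=0$, and $Q(B'+B'')\le Q(B')+\tr B''$ for $B''\ge0$. So $\av{Q(\tilde B)}\le\av{\zeta_0Q_u}\les1$. We can therefore fix $K$, independent of $J$, such that $M(x):=(\Id+\tilde B(x))^{-1/2}$ satisfies
\[
|x-y|+|M-\Id|+|M^{-1}-\Id|\le K-2
\]
on a set $G''\subset G$ with $\mu_0(G\setminus G'')\le\delta/2$.

Consider the frames $(\sigma,x,y,M(x))$ with $x\in G''$ and $\sigma\in[\theta,2\theta]$. Note that $(M-M^{-1})z=-\tilde BMz$. We insert Lemma~\ref{diff} into the first line of \eqref{Z} and \eqref{rot2} into the second. Applying \eqref{tilt} to the indicator functions of the exceptional sets, we find
\begin{equation}\label{inmeas}
\eta v_0=o(1),\qquad\eta v_1=O(1),\qquad\text{hence}\qquad\eta\Gamma=o(1),
\end{equation}
with respect to $d\mu_0(x)\frac{d\sigma}\sigma d\gamma(z)$. Here we also used \eqref{tails} to discard $\{\eta<1\}$.

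\medskip
{\it Step 6} [Smallness of the excess]
To integrate \eqref{inmeas} in $z$ we need a bound on $q$. We obtain it by deforming $\Id$ slowly into $M(x)$. Let $\tau_1$ be large. Starting from $(2e^{\tau_1}\theta,x,y,\Id)$, we solve \eqref{ode} with $h=\bar m=0$, taking $\bar N=-\tau_1^{-1}\log M(x)$ on $[0,\tau_1]$ and $\bar N=0$ on $[\tau_1,\tau_1+\log2]$. For large $J$ these are $K$-frames, and on the second interval they are the frames of Step 5.

We have $|\bar N|\le K/\tau_1$, and $|N|\les1+q+\cT$ by \eqref{s1}. So we can fix $\tau_1$, independent of $J$, such that \eqref{dE}, \eqref{R2} and \eqref{n} give, for large $J$,
\[
\dot\E\le2\E-\tfrac12q+C(1+n+t).
\]
The initial excess is $O(1)$ by \eqref{untilted}, and $\E\ge0$. Thus $\int_\theta^{2\theta}q\,\frac{d\sigma}\sigma=O(1)$.

We now argue with respect to $d\mu_0\frac{d\sigma}\sigma$ on $G''\times[\theta,2\theta]$. By \eqref{s1} we have $\av{|D(\eta v_i)|}=O(1)$, and by \eqref{inmeas} the medians of $\eta|v_i|$ are $O(1)$. So $\av{\eta|v_i|}=O(1)$, and therefore $\av{|\nabla(\eta\Gamma)|}=O(1)$. Applying \eqref{iso} to $(\eta\Gamma-\lambda)_+$ for arbitrary $\lambda>0$ and using \eqref{inmeas} again, we obtain $\E=o(1)$.

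Together with \eqref{tails}, this shows that $\cI=o(1)$ for the frames of Step 5. We fix $J$ large. For all $x\in G''$ outside a set of measure $\delta/2$, Proposition~\ref{decay} then applies at some scale $\sigma\ge J^{-J}$, with $\cI$ so small that $\nabla T\ge\frac12(1+K)^{-2}\Id$ in $B_{\beta\sigma}(x)$. This proves the claim.
\end{proof}

Since nothing depends on $d$, we can now let it tend to infinity.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $H_0$ be the countable set of rational vectors with finitely many nonzero entries. We may assume that $\|\rho_i\|_p\le\Lambda$.

\medskip
{\it Step 1} [The data]
The complement of $G_\Lambda(\rho_i)$ is the projection of a Borel set, so $G_\Lambda(\rho_i)$ is universally measurable. Up to $\mu_i$-measure $\delta$, we replace it by a subset $G_i$ which is compact in the product topology. Then $f_i:=(5-10\Lambda\dist(\cdot,G_i))_+$ is Borel. On $\{f_i>0\}$, the function $\log\rho_i$ is bounded by $\Lambda$ and is H\"older continuous with some constant $L(\Lambda)$. We extend it from this set to the bounded Borel function
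\[
V_i(x):=\min\Big(\Lambda,\ \inf\{\log\rho_i(x+h)+L|h|^\alpha:\ h\in H_0,\ f_i(x+h)>0\}\Big),
\]
which satisfies $[V_i]_\alpha\le L$. Let $G:=G_0\cap T^{-1}(G_1)$. If $d<\infty$, Proposition~\ref{uniform} applies directly.

\medskip
{\it Step 2} [Approximation when $d=\infty$]
Let $\mathbb E_n$ be the conditional expectation given the first $n$ coordinates, and $f_i^n:=\mathbb E_nf_i$. Let $\rho_i^n$ be the normalization of the function equal to $e^{\mathbb E_nV_i}$ on $\{f_i^n>1\}$ and to $\mathbb E_n\rho_i$ elsewhere. These densities are bounded in $L^p$ and converge to $\rho_i$ a.e.\ and in $L^1$. For large $n$ they satisfy the hypotheses of Proposition~\ref{uniform} on $\R^n$, with constants depending only on $\Lambda$. Let $T_n$ be the optimal map between them, extended by the identity in the remaining coordinates. We claim that
\begin{equation}\label{stab}
|T_n-T|\to0\qquad\text{in $\mu_0$-measure.}
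\end{equation}

To transport $\rho_i^n\gamma$ to $\mu_i$, leave the common mass in place. The remaining mass $\eps_n\to0$ can be moved at cost $\les\eps_n\log(C/\eps_n)$, by Talagrand's inequality and the $L^p$ bound. Hence the optimal costs converge. By tightness, lower semicontinuity of the cost and uniqueness, the optimal plans converge weakly for the product topology. Since the limit is induced by a map and $\rho_0^n\to\rho_0$ in $L^1$, each coordinate of $T_n$ converges in $\mu_0$-measure. Convergence of the costs upgrades this to $\sqrt{\rho_0^n}(T_n-x)\to\sqrt{\rho_0}(T-x)$ in $L^2(\gamma;H)$, which proves \eqref{stab}.

Along a subsequence, $|T_n-T|\to0$ on a set of full $\mu_0$-measure. On this set $T$ is monotone, that is, $(T(x)-T(x'))\cdot(x-x')\ge0$ whenever $|x-x'|<\infty$.

By \eqref{stab} and martingale convergence, $f_0^n\to f_0$ and $f_1^n\circ T_n\to f_1\circ T$ in $\mu_0$-measure. Proposition~\ref{uniform} thus provides $r\le1/\Lambda$ such that, outside a set of measure $\delta$, every $x\in G$ is a point of $r$-regularity of infinitely many $T_n$. Since $\rho_0>0$ in $B_r(x)$, the quasi-invariance of $\gamma$ allows us to assume that $T_n\to T$ on $(x+H_0)\cap B_r(x)$. By equicontinuity, these $T_n$ converge on all of $B_r(x)$ to a map $\Phi_x$. The uniform bound on the Taylor remainders shows that $\Phi_x$ is differentiable and that $\nabla T_n\to\nabla\Phi_x$ pointwise in the strong operator topology. By Fatou's lemma for the Hilbert--Schmidt norms, $\Phi_x$ is $r$-regular at $x$.

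\medskip
{\it Step 3} [Gluing]
In either case, fix a set $A$ of full $\mu_0$-measure on which $|T-x|<\infty$ and $T$ is monotone. Call \emph{chart} at $x$ a map $\Phi$ on some ball $B_r(x)$, $r$-regular at $x$, such that $(x+H_0)\cap B_r(x)\subset A$ and $\Phi=T$ on this countable set. By the previous steps and quasi-invariance, every point of $G_\Lambda(\rho_0)\cap T^{-1}(G_\Lambda(\rho_1))$ outside a set of measure $3\delta$ has a chart of radius $r(\alpha,p,\Lambda,\delta)$.

Each chart is strongly monotone, so by the inverse function theorem it is a $C^{1,\alpha}$-diffeomorphism onto an open set. By continuity, the union of the graph of $T|_A$ with the graphs of all charts is monotone. Let $(a,b)$ belong to this union, with $a$ in the domain of a chart $\Phi$. Then $(\Phi(a+h)-b)\cdot h\ge0$ for all small $h$, so $b=\Phi(a)$. In the same way, if $b$ is in the image of $\Phi$, then $a=\Phi^{-1}(b)$.

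The charts therefore glue to a $C^{1,\alpha}$-diffeomorphism from the union $E$ of their domains onto the union $F$ of their images, and it agrees with $T$ on $A\cap E$. We redefine $T$ on $E$ accordingly. This proves (ii). Under the assumption of (i), $\mu_i(G_\Lambda(\rho_i))\to1$ as $\Lambda\to\infty$. Hence $\mu_0(E)=1$, and then $\mu_1(F)=1$.
\end{proof}

In finite dimension, partial regularity needs no global integrability of the densities. We close by showing that in the Wiener space the condition $p>1$ cannot be dropped.

\begin{proposition}\label{counter}
Let $d=\infty$ and $\rho_0=1$. There is a density $\rho_1$ of finite entropy, bounded away from zero and constant near almost every point, such that every version of $T$ is discontinuous at almost every point.
\end{proposition}

\begin{proof}
Let $\bar\gamma(a)$ be the one-dimensional Gaussian measure of $(a,\infty)$. For $k\ge3$ let $m_k:=1/(k\log^2k)$ and define $a_k$ by $\bar\gamma(a_k)=m_k$, so that $a_k/\sqrt{2\log k}\to1$. Set
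\[
\rho_1(x):=\prod_{k\ge3}\Big(1-m_k+\frac{m_k}{\bar\gamma(a_k+1)}\1_{x_k>a_k+1}\Big).
\]
Since $\sum m_k<\infty$, this is a probability density which is bounded away from zero. Its entropy is $\les\sum m_ka_k<\infty$. By the Borel--Cantelli lemma, almost every $x$ satisfies $x_k<a_k$ for all large $k$. So $\rho_1$ is constant near almost every point.

Both measures are products, so $T$ acts on each coordinate by the monotone rearrangement $T_k$, and $T_k\ge a_k+1$ on $[a_k,\infty)$. For rational $r>0$,
\[
\sum_k\bar\gamma(a_k-r)\ge\sum_km_ke^{ra_k-r^2/2}=\infty .
\]
By the second Borel--Cantelli lemma, almost every $x$ satisfies $a_k-r<x_k<a_k$ for infinitely many $k$. Since $T(x)-x\in\ell^2$, along these indices
\[
|T(x+re_k)-T(x)|\ge a_k+1-T_k(x_k)\ge1-o(1).
\]
Only countably many translations are involved, so by quasi-invariance this holds a.e.\ for every version of $T$. As $r$ is arbitrary, the proof is complete.
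\end{proof}

\end{document}
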